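\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Wr}{\mathfrak{W}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\fib}{fib}
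\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Closed orbits generate]{Closed orbits generate the wrapped Fukaya category of an Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An oriented Anosov flow on a closed three-manifold $M$ determines a non-Weinstein Liouville structure on $V=\R\times M$, and each closed orbit spans a Lagrangian cylinder in $V$. Cieliebak, Lazarev, Massoni and Moreno showed that these cylinders fail Abouzaid's criterion, and asked whether they split-generate the wrapped Fukaya category nonetheless. We prove that they generate it, for every such flow and over every field, once they are allowed to carry local systems. More precisely, the derived category has a bounded t-structure whose heart has finite length, and the simple objects are the closed orbits with irreducible local systems. Every graded exact Lagrangian is therefore built from a canonical finite collection of closed orbits, and no generator is redundant. We identify the category with a category of equivariant sheaves on the orbit plane. We also compute it for suspension flows, where over an algebraically closed field it turns out to be independent of the monodromy.
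\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To compute a wrapped Fukaya category one first needs generators. For a Weinstein manifold they are supplied by Morse theory: the cocores of the finitely many critical handles generate \cite{CDGG,GPS2}. The other general tool is Abouzaid's criterion \cite{A10}, which also produces only finite generating sets. When the Liouville flow is chaotic, it is not clear what should take the place of the critical points.

The basic examples come from hyperbolic dynamics. Let $\phi_t$ be a smooth Anosov flow, with generator $X$, on a closed connected three-manifold $M$. We assume that it is \emph{oriented}, meaning that its stable and unstable line bundles are. By work of Mitsumatsu and Hozoori \cite{M95,Ho}, see also \cite{Mas}, there are contact forms $\alpha_\pm$ annihilating $X$ such that
$$\lambda=e^{-s}\alpha_-+e^s\alpha_+$$
is a Liouville form on $V=\R_s\times M$, unique up to homotopy. This is the \emph{Anosov Liouville manifold} of the flow. Its skeleton is a copy of $M$, on which the Liouville flow is a reparametrization of $\phi_t$. Since $H_3(V)\neq0$, it is not Weinstein.

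\subsection{Generation by closed orbits}

Each simple closed orbit $\Lambda$ spans an exact Lagrangian cylinder $\LL_\Lambda=\R\times\Lambda$. Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM} introduced the \emph{orbit category} $\W_0(V)$, the full subcategory of the wrapped Fukaya category $\W(V)$ on these cylinders. They proved that its open-closed map misses the unit, and that no cylinder is split-generated by the others. They asked whether the cylinders nevertheless account for all of $\W(V)$ \cite[Remark 1.1 and Question 7.7]{CLMM}. As they explain, the Weinstein argument breaks down. A Lagrangian meets the skeleton in a link, and the flow stretches this link instead of moving it towards closed orbits.

We work over a field $\kk$. Objects of $\W(V)$ are graded and carry local systems of finite rank; the conventions are collected at the end of this section.

\begin{thm}[Generation]\label{thm:gen}
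Let $V$ be the Anosov Liouville manifold of an oriented Anosov flow on a closed three-manifold. Every object of $\W(V)$ is quasi-isomorphic to a finite twisted complex of shifts of objects $(\LL_\Lambda,E)$, where $\Lambda$ is a simple closed orbit and $E$ is an irreducible local system on $\Lambda$.
\end{thm}

The flow need not be transitive, and no passage to summands is needed. Moreover, the orbits needed for a given Lagrangian are canonical. Write $D\W(V)=H^0\Tw\W(V)$.

\begin{thm}[Jordan--H\"older property]\label{thm:JH}
The category $D\W(V)$ is idempotent complete. It has a bounded t-structure in whose heart every object has finite length. The simple objects are the suitably graded $(\LL_\Lambda,E)$ with $E$ irreducible, and they are pairwise non-isomorphic. In particular, they form a basis of $K_0(D\W(V))$.
\end{thm}

We call the composition factors of the cohomology objects of $L$ the \emph{factors} of $L$. They form a finite list of closed orbits with local systems, which is invariant under exact isotopies of $L$ and is empty exactly when $HW^*(L,L)=0$.

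\begin{cor}\label{cor:main}
Let $V$ be as above.
\begin{enumerate}
\item An object is split-generated by $\W_0(V)$ if and only if all its factors carry the trivial local system.
\item $\W(V)$ is not split-generated by finitely many objects. Hence it is not homologically smooth, and its open-closed map misses the unit.
\item If $\kk$ has characteristic zero, then $HW^*(L,L)=0$ for every exact cylindrical Lagrangian plane $L\subset V$.
\end{enumerate}
\end{cor}

This settles the alternative of \cite[Question 7.7]{CLMM}. Taken literally, $\W_0(V)$ does not split-generate. If $\operatorname{char}\kk\neq2$, it already misses $\LL_\Lambda$ with its other spin structure. But local systems on the cylinders are all that it misses.

\subsection{A model on the orbit plane}

The orbits of the lifted flow on $\widetilde M$ form a plane $P$ with two transverse foliations and an action of $\pi_1(M)$. In Section~\ref{sec:plane} we define a category $\CC$ of sheaves on $P$, and a t-structure on the category $\CC_{\pi_1(M)}$ of its equivariant objects.

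\begin{thm}[Orbit plane model]\label{thm:model}
$\Tw\W(V)^{op}$ is equivalent to the category of compact bounded objects of $\CC_{\pi_1(M)}$.
\end{thm}

The proofs go as follows. The form $\lambda$ embeds $V$ as a Liouville hypersurface in $S^*M$, whose core is a conormal of the weak-stable foliation. A Lagrangian in $V$ thus gives a sheaf on $M$, and wrapping this sheaf gives a compact object of $\CC_{\pi_1(M)}$. That category is generated by half-open unstable segments. Each segment is the union of its shorter subsegments, so compactness forces a linear relation between finitely many translates of a segment. We follow the leading term of this relation along the segment. It can only change where two translates tie, that is, at a stable leaf fixed by a nontrivial element of $\pi_1(M)$. Such a leaf contains a closed orbit.

\begin{remark}
Several ingredients come from earlier work.
\begin{enumerate}
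\item Studying $\W(V)$ through a Liouville hypersurface embedding in a cosphere bundle is the doubling method of Ganatra, Pardon and Shende \cite{GPS2,GPS3}. The passage to sheaves combines \cite{GPS3} with Kuo's wrapping formula \cite{Kuo}, in the spirit of \cite{NZ}.
\item The category $\CC$ is a foliated version of Tamarkin's category \cite{Ta}.
\item The leading term argument is modelled on the Newton polygon of a Mahler equation \cite{CDDM,Ro}. The analogy is suggested, for suspension flows, by the relation between equivariant Tamarkin categories and Novikov rings \cite{Kuw}.
\end{enumerate}
\end{remark}

\subsection{Torus bundle domains}

Bowden and Massoni \cite{BM} proved that $V$ depends only on the oriented orbit equivalence class of the flow. In the other direction, Bowden and Colin \cite{BC} recover the free homotopy classes of closed orbits from the contact structures $\ker\alpha_\pm$ when $M$ is atoroidal. It is asked in \cite[Question 7.1]{CLMM} whether the orbit category alone determines the flow. We show that it does not, by computing it for the \emph{torus bundle domains}. These come from the suspensions of matrices in $\mathrm{SL}(2,\Z)$ of trace greater than $2$. They are also the starting point of the recent construction of fake Weinstein manifolds in \cite{FW}.

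\begin{thm}[Torus bundle domains]\label{thm:torus}
In a torus bundle domain, the wrapped Floer cohomology between any two of the simple objects of Theorem~\ref{thm:JH} is concentrated in degrees $0$ and $1$, and has countably infinite dimension in degree $1$. The orbit categories of any two torus bundle domains are quasi-equivalent. If $\kk$ is algebraically closed, so are their categories $\Tw\W(V)$.
\end{thm}

\medskip
\textbf{Gradings and coefficients.} We use the wrapped categories of \cite{GPS1,GPS2}, with the $\Z$-grading of \cite[Lemma 2.3]{CLMM}. This is the grading defined by the Lagrangian plane field $\langle\partial_s,X\rangle$. An object is an exact Lagrangian, closed or cylindrical at infinity, with a grading, a spin structure and a $\kk$-local system of finite rank. Local systems only change the coefficients with which disks are counted, and the results we quote from \cite{GPS1,GPS2,GPS3} hold for them with the same proofs. The objects of $\W_0(V)$ carry the trivial local system, a fixed spin structure and any grading. We prove nothing over $\Z$, nor about Lagrangians with nonzero Maslov class.

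\section{Sheaves on the orbit plane}\label{sec:plane}

For a manifold $N$, let $\Sh(N)$ be the stable $\infty$-category of sheaves of complexes of $\kk$-vector spaces. All functors are derived, $\Hom=H^0\RHom$, and $\Gamma_!$ denotes sections with compact support. We write $D^{\geq n}$ for the complexes, or sheaves, with cohomology in degrees $\geq n$. For the microsupport $\MS$ we follow \cite{KS}; see \cite{RS} for unbounded complexes. Microsupport is invariant under $C^1$ changes of coordinates \cite[Proposition 5.1.1]{KS}.

Let $Z\subset T^*N$ be closed, conic and contain the zero section; we identify it with a closed subset of $S^*N$. The subcategory $\Sh_Z(N)$ of sheaves with microsupport in $Z$ is closed under limits and colimits. Its inclusion has a left adjoint $\Wr_Z$, which commutes with colimits as an endofunctor of $\Sh(N)$.

\subsection{The orbit plane}

We use the following standard facts \cite{Ba,Fe}. The orbit space $P$ of the lifted flow is a plane, and the projection $q:\widetilde M\to P$ is a trivial $\R$-bundle. The weak foliations, which are $C^1$, descend to two transverse oriented foliations of $P$ by properly embedded lines. A stable leaf meets an unstable leaf at most once.

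The stabilizer in $\pi_1(M)$ of a stable leaf is trivial or infinite cyclic. In the second case it is the stabilizer of a unique point $p$ of the leaf, called \emph{periodic}. Each of its nontrivial elements acts on either leaf through $p$ as a topological expansion or contraction with fixed point $p$. The $\pi_1(M)$-orbits of periodic points correspond to the simple closed orbits.

Let $\alpha_u$ and $\alpha_s$ be $1$-forms defining the weak-stable and weak-unstable foliations of $M$, respectively. We draw stable leaves horizontally and unstable leaves vertically, and ``up'' is the direction on which $\alpha_u$ is negative. In a product chart $(x,y)$, with $y$ increasing upwards, we write covectors as $\xi\,dx+\eta\,dy$. Put
$$U=\{\eta<0\},\qquad Z_P=T^*P\setminus\{\eta<0,\ \xi\neq0\},\qquad \Wr=\Wr_{Z_P}.$$

A \emph{bar} is a segment $J=(b,a]$ of an unstable leaf, open at the bottom and closed at the top. A \emph{rectangle} is a relatively compact subset $I\times(b,a]$ of a product chart, where $I$ is an open interval. If instead $I$ is half-open, we speak of a \emph{null rectangle}. Every bar is a vertical slice of a rectangle. Every compact segment of a stable leaf lies in the top side of a rectangle.

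\begin{lemma}\label{lem:rect}
Let $F\in\Sh(P)$.
\begin{enumerate}
\item $\MS(F)\cap U=\emptyset$ if and only if $\RHom(\kk_R,F)=0$ for all rectangles $R$.
\item If $\MS(F)\subset Z_P$, then $\RHom(\kk_R,F)=0$ for all null rectangles $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the cut-off lemma \cite[Proposition 5.2.3]{KS} for a vertical ray.

For (2), take $R=(x,x']\times(b,a]$; the other case is symmetric. Enlarge $R$ slightly upwards and to the right to an open box. Identify this box with $\R^2$, so that $R$ becomes the closed negative quadrant. The complement of $R$ is an increasing union of regions lying above graphs of decreasing diffeomorphisms of $\R$. Such a graph can be pushed down past any compact set by a compactly supported isotopy through such graphs. Their downward conormals lie in $\{\xi<0,\eta<0\}$. By the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS}, $F$ has the same sections over each of these regions as over the box. The same then holds for their union.
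\end{proof}

\subsection{The category $\CC$}

Let $\TT$ and $\NN\subset\TT$ be the stable subcategories of $\Sh(P)$ generated under colimits by the sheaves $\kk_R$, for rectangles and for null rectangles respectively. By Lemma~\ref{lem:rect}, $\TT$ is the left orthogonal of $\Sh_{T^*P\setminus U}(P)$, and $\Wr$ kills $\NN$. Define
$$\CC=\TT\cap\Sh_{Z_P}(P).$$
This category is presentable and closed under colimits in $\Sh(P)$.

Let $F\in\TT$. Then $\MS(F)\subset\{\eta\leq0\}$, since this holds for rectangles. By the mirror image of Lemma~\ref{lem:rect}(1), the complex $\Gamma(I\times(b,b'),F)$ does not depend on $b'>b$. For a point $b$ on an unstable leaf $u$, put
$$T_bF=\colim_I\Gamma(I\times(b,b'),F),$$
where $I$ shrinks to $u$. For $b<a$ on $u$, restriction gives maps $T_bF\to F_a\to T_aF$, and
\begin{equation}\label{eq:T}
F_z=\colim_{b\uparrow z}T_bF,\qquad \colim_{b\to+\infty}T_bF=0.
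\end{equation}
Indeed, the second colimit is also a colimit of stalks. So it commutes with colimits in $F$, and it vanishes for rectangles.

For a bar $J$ put $\beta(J)=\Wr(\kk_J)[-1]$. If $I\times J$ is a rectangle with slice $J$, then $\beta(J)=\Wr(\kk_{I\times J})$. This follows from Mayer--Vietoris, because the rectangle is a union of two null rectangles meeting along $J$. Hence, for $Y\in\CC$ and any such $I$,
\begin{equation}\label{eq:bar}
\RHom(\beta(b,a],Y)=\RHom(\kk_{I\times(b,a]},Y)=\fib(T_bY\to T_aY).
\end{equation}
For $b<t<a$ there is an exact triangle $\beta(t,a]\to\beta(b,a]\to\beta(b,t]$, and $\beta(b,a]=\colim_{t\downarrow b}\beta(t,a]$.

\subsection{Wrapping is bounded below}

The next proposition plays the role of a lower bound on the degrees of Reeb chords.

\begin{proposition}\label{prop:bounded}
For $F\in\TT$, the cone of $F\to\Wr F$ lies in $\NN$, and in particular $\Wr F\in\CC$. For any $F\in\Sh(P)$ in $D^{\geq0}$, we have $\Wr F\in D^{\geq-1}$.
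\end{proposition}

\begin{proof}
We first construct $\Wr\kk_R$ for a rectangle $R$.

\smallskip
\textit{Step 1: slabs.} Let $O\supset\overline R$ be a finite union of interiors of rectangles. Let $\Sigma$ be a finite union of stable leaves containing the horizontal sides of these rectangles and of $R$. It cuts each rectangle into horizontal strips. Two overlapping strips have the same top leaf and the same bottom leaf, as one sees by following the unstable leaf through a common point. So the components of $O\setminus\Sigma$ are interiors of rectangles
$$R_j=I_j\times(b_j,a_j],\qquad 1\leq j\leq N.$$
These \emph{slabs} are pairwise disjoint and cover $O$. Number them from top to bottom, so that $i<j$ whenever the bottom side of $R_i$ overlaps the top side of $R_j$. This is possible because stable leaves separate $P$. Then $R_i\cap\overline{R_j}=\emptyset$ for $i<j$.

Let $\iota_j:\Sh(I_j)\to\Sh(P)$ send $A$ to $A\boxtimes\kk_{(b_j,a_j]}$, extended by zero, and let $\rho_j$ be its right adjoint. Then $\rho_j\iota_j=\mathrm{id}$, and $\rho_i\iota_j=0$ for $i<j$.

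Let $\NN'\subset\NN$ be generated by the $\iota_j\kk_I$ with $I\subset I_j$ half-open. A sheaf on an interval is constant if and only if it is right orthogonal to all such $\kk_I$. So $F$ is right orthogonal to $\NN'$ if and only if every $\rho_jF$ is constant. Also, $\iota_jA\in\NN'$ whenever $\Gamma_!(A)=0$, since $A$ is then left orthogonal to the constant sheaves. Let $\Wr'$ be the localization of $\Sh(P)$ with kernel $\NN'$.

\smallskip
\textit{Step 2: $\Wr'\kk_R$ is a finite extension of sheaves $\iota_jA$ with $A\in D^{\geq0}$.} The sheaf $\kk_R$ is a finite extension of sheaves $\iota_m\kk_I$ with $I\subset I_m$ an open interval. Each of these agrees with $F_m=\iota_m\kk_{I_m}$ modulo $\NN'$. So it suffices to treat $F_m$, for which $\rho_iF_m$ is constant when $i\leq m$.

We construct $F_j$ for $j>m$ by induction. Suppose that $F_{j-1}$ is an extension of sheaves $\iota_iA$ with $i<j$ and $A\in D^{\geq0}$, and that $\rho_iF_{j-1}$ is constant for $i<j$. Since $F_{j-1}\in D^{\geq0}$ vanishes on $R_j$, the sheaf $A_j=\rho_jF_{j-1}$ lies in $D^{\geq1}$. Put
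$$A'_j=\fib\big(A_j\to\Gamma_!(A_j)[1]\otimes\kk_{I_j}\big),\qquad F_j=\cone\big(\iota_jA'_j\to F_{j-1}\big),$$
using the unit and counit maps. Then $A'_j\in D^{\geq1}$ and $\Gamma_!(A'_j)=0$. So $F_j$ is again an extension of the required kind, and it agrees with $F_{j-1}$ modulo $\NN'$. The sheaf $\rho_jF_j$ is constant, and $\rho_iF_j=\rho_iF_{j-1}$ for $i<j$. Thus $F_N=\Wr'F_m$.

\smallskip
\textit{Step 3: over $O$, the microsupport of $F=\Wr'\kk_R$ lies in $Z_P$.} Inside a slab, $F$ is vertically constant, so its microsupport lies in $\{\eta=0\}$. A point of $O\cap\Sigma$ has a slab $R_j$ below it and another slab above it. The cone of $\iota_j\rho_jF\to F$ is vertically constant on both slabs and is killed by $\rho_j$. So it is vertically constant near the point. Since $\rho_jF$ is constant, $\iota_j\rho_jF$ has microsupport in $\{\xi=0\}$ near the point. The claim follows.

\smallskip
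\textit{Step 4: passage to the limit.} Choose an increasing sequence $(O_n,\Sigma_n)$ with $\bigcup O_n=P$. The categories $\NN'_n$ increase, so the sheaves $\Wr'_n\kk_R$ form a direct system. Its colimit lies in $D^{\geq0}$, has microsupport in $Z_P$, and agrees with $\kk_R$ modulo $\NN$. It is therefore $\Wr\kk_R$. The first assertion follows by taking colimits of rectangles.

\smallskip
\textit{Step 5: general $F$.} For $p\in P$, let $(-\infty,p]$ be the lower unstable half-leaf at $p$, and consider the triangle
$$\kk_{(-\infty,p)}\to\kk_{(-\infty,p]}\to\kk_p.$$
The first term has microsupport in $\{\eta\geq0\}$, so it is fixed by $\Wr$. The second is sent to $\colim_b\beta(b,p][1]\in D^{\geq-1}$. Hence $\Wr\kk_p\in D^{\geq-1}$.

For $z\in P$, the functor $F\mapsto(\Wr F)_z$ preserves colimits. By Verdier duality \cite[Theorem 5.5.5.1]{Lu} it equals $\Gamma_!(P,K_z\otimes F)$ for some sheaf $K_z$. The stalk of $K_z$ at $p$ is $(\Wr\kk_p)_z$. So $K_z\in D^{\geq-1}$, which gives the second assertion.
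\end{proof}

\subsection{The t-structure}

For a stable leaf $c$ put
$$Q_cF=\Gamma_!(c,F|_c)[1].$$
This functor preserves colimits and kills $\NN$, so $Q_c\Wr F=Q_cF$ for $F\in\TT$. In particular $Q_c\beta(J)=\kk$ if $c$ meets $J$, and it is zero otherwise.

Let $P_c$ be the open half-plane below $c$. We order the stable leaves partially by writing $c\leq s$ if $P_c\subset P_s$. This order is $\pi_1(M)$-invariant. We identify a point of an unstable leaf with the stable leaf through it, and the order is then the usual one on that unstable leaf.

For $F\in\TT$ we have $\Gamma_!(\overline{P_c},F)=0$, as one checks on rectangles. So $Q_cF=\Gamma_!(P_c,F)[2]$, and we get natural \emph{persistence maps}
$$Q_cF\to Q_sF,\qquad c\leq s.$$
For $F=\beta(J)$ this is the identity of $\kk$ when both leaves meet $J$.

Given $e:\beta(J)\to Y$, let $e(c)\in H^0Q_cY$ be the image of $1\in Q_c\beta(J)$, with $e(c)=0$ if $c$ misses $J$. If $c$ meets $J$ and $c\leq s$, the persistence map sends $e(c)$ to $e(s)$.

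\begin{lemma}\label{lem:germ}
Let $Y\in\CC\cap D^{\geq0}$, let $e:\beta(b,a]\to Y$, and let $t\in(b,a]$.
\begin{enumerate}
\item For every stable leaf $c$ we have $Q_cY\in D^{\geq0}$. For $z\in c$ there is a natural inclusion $H^0(Y)_z\subset H^0Q_cY$.
\item If $e(t)=0$, then $e$ vanishes on $\beta(t',a]$ for some $t'<t$.
\item If $e$ vanishes on $\beta(t,a]$, then $e(t)\in H^0(Y)_z$ for every point $z$ of the leaf $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:bar}, $e$ is a section of $H^0(Y)$ over $I\times(b,a+\epsilon)$ which vanishes above $a$. Suppose that its germ at some point $(x,t)$ vanishes. Then $e$ vanishes on $I'\times(t',a+\epsilon)$ for some $I'\ni x$ and $t'<t$, since sections do not depend on the upper limit. By \eqref{eq:bar} again, $e$ vanishes on $\beta(t',a]$, and so on $I\times(t',a+\epsilon)$. Thus the germs of $e$ along $I\times\{t\}$ are all zero or all nonzero.

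By \eqref{eq:T} and \eqref{eq:bar}, every germ of $H^0(Y)$ is the germ of some such $e$. Hence local sections of $H^0(Y)|_c$ have open support. So $H^0\Gamma_!$ of $Y$ vanishes on $c$, and on the two closed half-leaves $c_\pm$ starting at $z$. The Mayer--Vietoris triangle
$$\Gamma_!(c_-,Y)\oplus\Gamma_!(c_+,Y)\to Y_z\to Q_cY$$
now gives (1). By naturality the inclusion sends the germ of $e$ to $e(c)$, so the first paragraph gives (2).

In (3), $e$ factors through $\beta(b,t]$. After raising $b$, the bar $(b,t]$ is a slice of a rectangle whose top side contains $z$. Then $e(t)$ is the image of the germ at $z$ of the corresponding section.
\end{proof}

Let $G\subset\pi_1(M)$ be any subgroup. Let $\CC_G$ be the category of $G$-equivariant objects of $\CC$, and let $\Ind Y=\bigoplus_{g\in G}gY$ be the left adjoint of the forgetful functor. We give $\CC_G$ the t-structure in which $\CC_G^{\leq0}$ is generated under colimits and extensions by the objects $\Ind\beta(J)$ \cite[Proposition 1.4.4.11]{Lu}. Denote its heart by $\cA_G$. An object is \emph{bounded} if it lies in $\CC_G^{\geq-n}\cap\CC_G^{\leq n}$ for some $n$. It is \emph{compact} if $\RHom$ out of it commutes with colimits.

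\begin{proposition}\label{prop:t}
We have $\CC_G^{\geq0}=\CC_G\cap D^{\geq0}$. The heart $\cA_G$ is a Grothendieck abelian category, closed under filtered colimits in $\CC_G$. The functors $Q_c$ are t-exact. If $Y$ is bounded below and all $Q_cY$ have cohomology in degrees $[m,n]$, then $Y\in\CC_G^{\geq m}\cap\CC_G^{\leq n}$.
\end{proposition}

\begin{proof}
By definition, $Y\in\CC_G^{\geq0}$ if and only if all the complexes \eqref{eq:bar} lie in $D^{\geq0}$. This holds if $Y\in D^{\geq0}$. Conversely, by \eqref{eq:T} each stalk of $Y$ is an iterated filtered colimit of these complexes. This proves the first claim. So $\CC_G^{\geq0}$ is closed under filtered colimits, which gives the second \cite[Remark 1.3.5.23]{Lu}.

The functor $Q_c$ is right t-exact by its values on bars, and left t-exact by Lemma~\ref{lem:germ}(1). The same lemma, applied to the lowest cohomology sheaf, shows that a bounded below object killed by all $Q_c$ is zero. Apply this to $\tau_{<m}Y$ and $\tau_{>n}Y$.
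\end{proof}

In particular $\Ind\beta(J)\in\cA_G$, and the $Q_c$ are exact and jointly faithful on $\cA_G$. Every nonzero object of $\cA_G$ receives a nonzero map from some $\Ind\beta(J)$, since otherwise it would lie in $\CC_G^{\geq1}$.

\section{Compact objects and closed orbits}\label{sec:compact}

In this section we classify the compact bounded objects of $\CC_G$.

\subsection{The objects attached to closed orbits}

Let $p\in P$ have nontrivial stabilizer $G_p\cong\Z$, and let $E$ be a finite-dimensional representation of $G_p$. Put
$$\ell_p=\Wr(\kk_{(-\infty,p]})[-1]=\colim_{b\to-\infty}\beta(b,p],\qquad S(p,E)=\bigoplus_{g\in G/G_p}g(E\otimes\ell_p).$$
Then $S(p,E)\in\cA_G$, and it depends exactly on $E$. We have
\begin{equation}\label{eq:QS}
Q_cS(p,E)=\bigoplus gE,
\end{equation}
where the sum runs over the cosets $gG_p$ such that $c$ meets $(-\infty,gp]$.

Suppose that $c$ contains a point $p'$ with $G_{p'}\neq1$. Then $G_{p'}$ permutes freely the summands with $gp\neq p'$. Indeed, a nontrivial element of $G_{p'}$ fixing $gp$ fixes the point $c\cap(-\infty,gp]$. That point must then equal both $p'$ and $gp$.

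\begin{lemma}\label{lem:hom}
For $Y\in\CC_G$ there is a natural isomorphism
$$\RHom(S(p,E),Y)\cong\RHom_{G_p}(E,Y_p).$$
In particular, $S(p,E)$ is compact.
\end{lemma}

\begin{proof}
Let $\cdots\to C_n\to C_{n+1}\to\cdots$ be a sequence of complexes indexed by $\Z$, on which a generator of $G_p$ acts by shifting the index by one. We claim that $\lim C_n\to\colim C_n$ induces an isomorphism on $\RHom_{G_p}(E,-)$. After tensoring with $E^\vee$ we may assume $E=\kk$. The structure map followed by the shift back is an endomorphism $\sigma$ of $C_0$, and the map in question is
$$\RHom_{\kk[\sigma]}(\kk[\sigma^{\pm1}],C_0)\to C_0\to\kk[\sigma^{\pm1}]\otimes_{\kk[\sigma]}C_0.$$
Taking $G_p$-invariants means taking the fiber of $1-\sigma$. Both arrows then become isomorphisms, because $1-\sigma$ is invertible on $\kk[\sigma^{\pm1}]/\kk[\sigma]$. This proves the claim.

By \eqref{eq:bar},
$$\RHom(\ell_p,Y)=\fib\Big(\lim_{b\to-\infty}T_bY\to T_pY\Big).$$
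Also $T_pY=\lim_{a\downarrow p}T_aY$, since $\colim_{a\downarrow p}\kk_{(p,a]}=0$. Apply the claim along a $G_p$-orbit in each half of the unstable leaf of $p$. After applying $\RHom_{G_p}(E,-)$, the first term may be replaced by $\colim_{b\uparrow p}T_bY$ and the second by $\colim_{a\to+\infty}T_aY$. By \eqref{eq:T} these are $Y_p$ and $0$.
\end{proof}

\begin{lemma}\label{lem:simple}
If $E$ is irreducible, then $S(p,E)$ is a simple object of $\cA_G$. Two such objects are isomorphic only if the pairs $(p,E)$ are conjugate under $G$.
\end{lemma}

\begin{proof}
Let $0\neq Y\subset S=S(p,E)$, and choose a nonzero $e:\beta(b,a]\to Y$. Let $t\in(b,a]$ be the lowest point such that $e$ vanishes on $\beta(t,a]$. By Lemma~\ref{lem:germ}(2), $e(t)\neq0$. It is killed by the persistence maps to the leaves just above $t$.

These maps are injective on each summand $gE$ of \eqref{eq:QS} for which $gp$ lies strictly above $t$, once the leaf is close enough to $t$. So, after translating by $G$, the leaf $t$ contains $p$ and $e(t)$ lies in the summand $E$. By Lemma~\ref{lem:germ}(3) and irreducibility, the subspace $H^0(Y)_p\subset Q_tS$ contains this summand.

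By Lemma~\ref{lem:hom}, the identity of $S$ corresponds to an equivariant map $E\to H^0(S)_p\subset Q_tS$. Its image lies in the summand $E$, because the other summands are permuted freely. So the identity factors through $Y$, and $Y=S$.

Similarly, a nonzero map $S(p',E')\to S(p,E)$ gives a nonzero equivariant map from $E'$ to \eqref{eq:QS}, where $c\ni p'$. Its image must lie in a summand with $gp=p'$. This proves the second claim.
\end{proof}

Let $\PP_G\subset\cA_G$ consist of the objects of finite length whose composition factors are of the form $S(p,E)$. It is closed under subobjects, quotients and extensions, and its objects are compact in $\CC_G$.

\subsection{Finitely generated objects have finite length}

Call $Y\in\cA_G$ \emph{finitely generated} if it is not a directed union of proper subobjects. This property passes to quotients. Call $Y$ \emph{cyclic} if it is a quotient of some $\Ind\beta(J)$. Note that $\Ind\beta(J)$ is itself not finitely generated.

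\begin{lemma}\label{lem:kernel}
If $Y$ is finitely generated and $Y/K\in\PP_G$, then $K$ is finitely generated.
\end{lemma}

\begin{proof}
Let $K=\bigcup K_i$ be a directed union, so that $\colim K/K_i=0$. Since $Y/K$ is compact, the extension class $Y/K\to K[1]$ becomes zero in some $(K/K_i)[1]$. Then $K/K_i$ is a summand of $Y/K_i$, so it is finitely generated. Hence $K=K_j$ for some $j$.
\end{proof}

The next proposition is where the closed orbits appear.

\begin{proposition}[Leading term argument]\label{prop:cyclic}
A finitely generated cyclic object lies in $\PP_G$.
\end{proposition}

\begin{proof}
Let $Y$ be generated by $e:\beta(J)\to Y$, where $J=(b,a]$. For $t\in[b,a]$, let $Y^t$ be the image of $\Ind\beta(t,a]$ in $Y$. Thus $Y^b=Y$ and $Y^a=0$, and $Y^t=\bigcup_{t'>t}Y^{t'}$ for $t<a$. For a stable leaf $s$, the space $Q_sY^t$ is spanned by the vectors $g\cdot e(g^{-1}s)$ with $g^{-1}s\in(t,a]$.

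\smallskip
\textit{Step 1: a relation.} Since $Y$ is finitely generated, $Y=Y^c$ for some $c\in J$. So $e(c)$ is a linear combination of vectors $g\cdot e(g^{-1}c)$ with $g^{-1}c\in(c,a]$, and for these $g\neq1$. We obtain a relation
\begin{equation}\label{eq:rel}
\sum_{g\in B}m_g\;g\cdot e(g^{-1}c)=0\quad\text{in }Q_cY,
\end{equation}
where $B\subset G$ is finite, $1\in B$, all $m_g\in\kk$ are nonzero, and all $g^{-1}c$ meet $J$.

\smallskip
\textit{Step 2: for each $t\in[c,a]$ there is $t'<t$ with $Y^{t'}/Y^t\in\PP_G$.} Consider the leaves $gt$ with $g\in B$ and $gt\geq c$. They form a finite set, which contains $t$. Let $s=g_0t$ be a maximal element of this set. Applying the persistence map from $c$ to $s$ to \eqref{eq:rel} gives
$$\sum_{g\in B}m_g\;g\cdot e(g^{-1}s)=0\quad\text{in }Q_sY.$$
Only terms with $g^{-1}s\in J$ contribute. For these $g^{-1}s\geq t$, since otherwise $gt>s\geq c$, against maximality. The terms with $g^{-1}s>t$ lie in $Q_sY^t$. Let $\bar e$ be the composite of $e$ with $Y\to Y/Y^t$. Translating by $g_0^{-1}$, we find
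\begin{equation}\label{eq:lead}
\Big(\sum_{g\in B,\ gt=s}m_g\;g_0^{-1}g\Big)\cdot\bar e(t)=0\quad\text{in }Q_t(Y/Y^t).
\end{equation}
The bracket is a nonzero element of the group ring of the stabilizer of the leaf $t$ in $G$.

If this stabilizer is trivial, then $\bar e(t)=0$, and we put $Y'=0$. Otherwise it equals $G_p\cong\Z$ for the periodic point $p$ of the leaf. By \eqref{eq:lead}, $\bar e(t)$ is killed by a nonzero Laurent polynomial, so it generates a finite-dimensional representation $E$ of $G_p$. By Lemma~\ref{lem:germ}(3), $E\subset H^0(Y/Y^t)_p$. Lemma~\ref{lem:hom} turns this inclusion into a map $S(p,E)\to Y/Y^t$. Let $Y'$ be its image; by naturality $E\subset H^0(Y')_p$.

In both cases $Y'\in\PP_G$ and $\bar e(t)\in Q_tY'$. Apply Lemma~\ref{lem:germ}(2) in the quotient $(Y/Y^t)/Y'$. It gives $t'<t$ with $Y^{t'}/Y^t\subset Y'$, as required.

\smallskip
\textit{Step 3: conclusion.} Let $t_0\geq c$ be the supremum of the $t$ with $Y/Y^t\in\PP_G$. Then $Y/Y^{t'}\in\PP_G$ for all $t'<t_0$, so $Y/Y^{t_0}\in\PP_G$ by Step 2. By Lemma~\ref{lem:kernel}, $Y^{t_0}$ is finitely generated. If $t_0<a$, it follows that $Y^{t_0}=Y^{t}$ for some $t>t_0$, a contradiction. So $t_0=a$ and $Y\in\PP_G$.
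\end{proof}

\begin{proposition}\label{prop:class}
A bounded object of $\CC_G$ is compact if and only if all its cohomology objects lie in $\PP_G$.
\end{proposition}

\begin{proof}
We first show that every finitely generated $Y\in\cA_G$ lies in $\PP_G$. Every nonzero object has a nonzero cyclic subobject. So $Y$ has an exhaustive filtration $(Y_\alpha)$, indexed by ordinals and continuous at limit ordinals, with $Y_0=0$ and cyclic successive quotients. We prove by induction that $Y_\alpha\in\PP_G$ whenever $Y_\alpha$ is finitely generated.

At a limit ordinal, a finitely generated $Y_\alpha$ equals an earlier term. If $Y_{\alpha+1}$ is finitely generated, then $Y_{\alpha+1}/Y_\alpha\in\PP_G$ by Proposition~\ref{prop:cyclic}. So $Y_\alpha$ is finitely generated by Lemma~\ref{lem:kernel}, and lies in $\PP_G$ by induction. Hence $Y_{\alpha+1}\in\PP_G$.

Now let $Y\in\CC_G$ be compact and bounded. After a shift, $Y\in\CC_G^{\leq0}$. If $H=\tau_{\geq0}Y$ is a directed union of subobjects, then $Y\to H$ factors through one of them, which must be all of $H$. So $H$ is finitely generated, and lies in $\PP_G$. In particular $H$ is compact, and therefore so is $\tau_{<0}Y$. Induction on the amplitude gives one implication. The other follows from Lemma~\ref{lem:hom}.
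\end{proof}

\section{From Lagrangians to sheaves}\label{sec:floer}

For a closed set $Z\subset S^*M$, let $\W(T^*M,Z)$ be the partially wrapped category of \cite{GPS2}. Its morphisms are direct limits of Floer groups over positive isotopies which avoid $Z$ at infinity. There are pushforward functors as $Z$ shrinks. We fix a real analytic structure on $M$ and use three results.

\begin{itemize}
\item[(A)] \cite[Lemma 2.32]{GPS1} and \cite[\S\S1.1--1.2]{GPS2}. Let $V_0\subset S^*M$ be a Liouville hypersurface, with completion $V$ and core $\cc$. Up to deformation, it gives an inclusion of Liouville sectors $V\times\C_{\mathrm{Re}\geq0}\subset T^*M$. At infinity, the interior of this sector is an arbitrarily small neighborhood $O$ of $V_0$, contactomorphic to the contactization $V\times\R$. Taking the product with a small arc around $+\infty$ is a fully faithful functor $\W(V)\to\W(V\times\C_{\mathrm{Re}\geq0},\cc\times\{+\infty\})$.
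\item[(B)] \cite[Theorem 1.1]{GPS3}. For a closed subanalytic isotropic $A\subset S^*M$, the idempotent completion of $\Tw\W(T^*M,A)^{op}$ is equivalent to the category of compact objects of $\Sh_A(M)$. Cotangent fibers corepresent stalks, and the pushforward to a smaller such stop $A'$ corresponds to $\Wr_{A'}$.
\item[(C)] \cite{GKS} and \cite[Theorem 1.2]{Kuo}. Contact isotopies of $S^*M$ act on $\Sh(M)$, and nonnegative ones give continuation maps $F\to F^w$. For every closed $Z$ we have $\Wr_ZF=\colim_wF^w$, where $w$ runs over a cofinal sequence of such isotopies with compact support in $S^*M\setminus Z$.
\end{itemize}

\subsection{$V$ as a Liouville hypersurface}

By \cite{Mas}, see also \cite[\S2.1]{CLMM}, we may take $\alpha_\pm$ to be small smoothings of $\alpha_u\mp\alpha_s$. View $\lambda_{(s,x)}$ as a covector at $x$. This gives an embedding $V\to T^*M$ which pulls the tautological form back to $\lambda$. It identifies $V$ with an open subset of the hypersurface $\{h=0\}\subset S^*M$, where $h(\zeta)=\zeta(X)$. So $V_0=[-1,1]\times M$ is a Liouville hypersurface.

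The lift $\hat\phi_t$ of the flow to $S^*M$ is a contact flow with Hamiltonian $h$. Its generator $\hat X$ therefore directs the characteristic foliation of $\{h=0\}$, which on $V$ consists of the Liouville trajectories. In $\{h=0\}$, every ray other than $[\pm\alpha_u]$ approaches $[\pm\alpha_s]$ in forward time. Among these four rays, $V_0$ contains only $[\alpha_u]$. Hence the core is
$$\cc=\{[\alpha_u(x)]:x\in M\}.$$

The grading of $T^*M$ by cotangent fibers induces our grading on $V$. Indeed, identify $TV$ with the contact distribution. The fibers of $S^*M$ give a Lagrangian plane field which contains $\partial_s$. It does not contain $\hat X$, because $dh$ is nonzero on the fibers. So it can be rotated around $\partial_s$ to $\langle\partial_s,\hat X\rangle=\langle\partial_s,X\rangle$.

Let $e_u$ span the unstable bundle, with $\alpha_u(e_u)>0$, and put
$$\Omega=\{[\zeta]\in S^*M:\zeta(e_u)>0\},\qquad Z_M=\cc\cup(S^*M\setminus\Omega).$$
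Both sets are invariant under $\hat\phi_t$. By hyperbolicity, compact subsets of $\Omega$ converge uniformly to $\cc$ as $t\to-\infty$. On $\widetilde M$, the intersections of $\Omega$ and $Z_M$ with $\{h=0\}$ are the pullbacks of $U$ and $Z_P$.

\begin{proposition}\label{prop:kappa}
There is a fully faithful functor $\kappa:\W(V)\to\W(T^*M,Z_M)$. The objects in its image become zero in $\W(T^*M,S^*M\setminus\Omega)$.
\end{proposition}

\begin{proof}
Apply (A) with $O\subset\Omega$, and let $\kappa$ be the composite with the pushforward. The second claim holds because the arc is a zero object of $\W(\C_{\mathrm{Re}\geq0})$.

For an open set $N\supset\cc$, write $\W_N=\W(T^*M,\cc\cup(S^*M\setminus N))$. The functor $\W(V)\to\W_O$ is fully faithful, since wrappings and holomorphic disks stay in the sector. It remains to show that $\W_O\to\W_\Omega$ is fully faithful.

Each of the sets $N=O$ and $N=\Omega$ carries a complete contact flow $\theta_t$ which preserves $\cc$ and contracts compact sets to it. On $\Omega$ this is $\hat\phi_{-t}$. On $O\cong V\times\R_r$ it is generated by $-X_\lambda-r\partial_r$, where $X_\lambda$ is the Liouville field. So $\cc$ has arbitrarily small neighborhoods $N_1\subset N$ with $\theta_t(N_1)\subset N_1$ for $t\geq0$.

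We claim that $\W_{N_1}\to\W_N$ is a quasi-equivalence. Every object can be isotoped into $N_1$ by the flow. Let $K,K'$ be objects of $\W_{N_1}$. A class in $HW^*(K,K')$ computed in $N$, or a relation between such classes, involves only a compact subset of $N\setminus\cc$. Applying $\theta_t$ for large $t$ moves this subset into $N_1$. This changes the classes only by the isomorphisms induced by the isotopies $\theta_tK$ and $\theta_tK'$, which take place in $N_1\setminus\cc$. So the pushforward is surjective and injective on $HW^*$.

Choose such neighborhoods with $O_1\subset\Omega_1\subset O\subset\Omega$. In the sequence
$$\W_{O_1}\to\W_{\Omega_1}\to\W_O\to\W_\Omega,$$
both composites of consecutive arrows are quasi-equivalences. Hence so are all three arrows.
\end{proof}

\subsection{Sheaves on $M$}

The stop $Z_M$ is not isotropic, so (B) does not apply to it directly. We deduce what we need from (B) and (C). We will use the following consequence of \cite[Proposition 5.4.14]{KS}. If $F$ is constructible with perfect stalks, and $\MS(F)$ and $\MS(H)$ are disjoint at infinity, then
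\begin{equation}\label{eq:tensor}
\RHom(F,H)=\Gamma(M,F^\vee\otimes H),\qquad F^\vee=\mathcal{H}om(F,\kk_M).
\end{equation}
Since $M$ is compact, the right side commutes with colimits in $H$.

\begin{proposition}\label{prop:sheaf}
To each object $K\subset T^*M$ with analytic Legendrian boundary $\partial K$ one can attach a constructible sheaf $F_K$ with perfect stalks and microsupport in $\partial K$. Off the front of $\partial K$, its stalks are the Floer complexes of $K$ with the cotangent fibers. For every closed $Z\subset S^*M$, the assignment $K\mapsto\Wr_ZF_K$ extends to a fully faithful exact functor $\Tw\W(T^*M,Z)^{op}\to\Sh_Z(M)$, which takes values in compact objects.
\end{proposition}

\begin{proof}
\textit{Step 1: the sheaves.} Let $A$ be a compact analytic Legendrian containing $\partial K$, and let $K^-$ be a small negative pushoff of $K$. The wrapping of $K^-$ towards $K$ converges to the stop $A$, so it is cofinal. Hence
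\begin{equation}\label{eq:stopped}
HW^*(K^-,K')=HF^*(K,K')
\end{equation}
for all objects $K'$ of $\W(T^*M,A)$. The same holds for any larger stop which agrees with $A$ near $\partial K$.

Let $F_K$ be the image of $K^-$ under (B). By \eqref{eq:stopped}, the functor that it represents on compact objects is unchanged when $A$ is enlarged. So $F_K$ does not depend on $A$. Its stalks are perfect, because stalks on $\Sh_A(M)$ are corepresented by compact objects and the groups \eqref{eq:stopped} have finite dimension.

\smallskip
\textit{Step 2: continuation maps.} Let $K_t$, $t\in[0,1]$, be a positive isotopy with analytic $\partial K_0$ and $\partial K_1$. Assume that it is short, so that $\partial K_t\cap\partial K_1=\emptyset$ for $t<1$. Its continuation element gives a map $F_{K_0}\to F_{K_1}$. This element becomes invertible in $\W(T^*M,\partial K_1)$, so the map exhibits $F_{K_1}$ as $\Wr_{\partial K_1}F_{K_0}$.

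Let $\psi_t$ be a nonnegative contact isotopy extending $\partial K_t$. The continuation map $F_{K_0}\to\psi_1F_{K_0}$ has the same universal property. Indeed, its target has microsupport in $\partial K_1$. It is also the colimit of the maps $F_{K_0}\to\psi_tF_{K_0}$ for $t<1$, and $\Wr_{\partial K_1}$ inverts these. So the two continuation maps are isomorphic.

\smallskip
\textit{Step 3: the functor.} Choose a Lagrangian $K$ in each of the countably many isotopy classes avoiding $Z$. Wrap it by a cofinal sequence as in (C), subdivided into short positive isotopies
$$K=K^{(0)}\leadsto K^{(1)}\leadsto\cdots.$$
After a small perturbation, the boundaries of all these Lagrangians are analytic and pairwise disjoint. Enumerate them, and let $A_n$ be the union of the first $n$ boundaries. Let $\mathcal D_n\subset\W(T^*M,Z\cup A_n)$ be the full subcategory on the negative pushoffs of the first $n$ Lagrangians, with all brane structures.

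By \eqref{eq:stopped}, the pushforward $\mathcal D_n\to\W(T^*M,A_n)$ is fully faithful. For the same reason, pushforward identifies a full subcategory of $\mathcal D_{n+1}$ with $\mathcal D_n$. So the union $\mathcal D$ has a functor to $\W(T^*M,Z)$, and a fully faithful functor $\mathcal D^{op}\to\Sh(M)$ given by $K\mapsto F_K$.

The first functor is the localization at the continuation elements, since $HW^*(K,K')=\colim_jHF^*(K^{(j)},K')$. By Step 2, $K\mapsto\Wr_ZF_K$ inverts these elements, so it descends to $\W(T^*M,Z)^{op}$. By (C), Step 2 and \eqref{eq:tensor},
\begin{align*}
\RHom(\Wr_ZF_{K'},\Wr_ZF_K)&=\RHom\big(F_{K'},\colim_jF_{K^{(j)}}\big)\\
&=\colim_j\RHom(F_{K'},F_{K^{(j)}}).
\end{align*}
Here \eqref{eq:tensor} applies to the colimit and to all its terms with $j$ large. The last complex computes $HW^*(K,K')$, so the functor is fully faithful. Compactness of $\Wr_ZF_K$ follows from \eqref{eq:tensor}.
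\end{proof}

\subsection{Descent to the orbit plane}

Regard sheaves on $M$ as equivariant sheaves on $\widetilde M$. The functor $q^*$ embeds equivariant sheaves on $P$ fully faithfully in $\Sh(M)$. It has left adjoint $q_![1]$ and right adjoint $q_*$. For an object $L$ of $\W(V)$, isotope $\kappa(L)$ to have analytic boundary and put
$$Y_L=\Wr\big(q_!F_{\kappa(L)}[1]\big).$$

\begin{proposition}\label{prop:descent}
The assignment $L\mapsto Y_L$ extends to a fully faithful exact functor from $\Tw\W(V)^{op}$ to the compact bounded objects of $\CC_{\pi_1(M)}$.
\end{proposition}

\begin{proof}
Put $F=F_{\kappa(L)}$. We first show that $\Wr_{Z_M}F=q^*Y_L$. Let $H\in\Sh_{Z_M}(M)$, and let $\mathrm{pr},\phi:M\times\R\to M$ be the projection and the flow.

Since $Z_M$ is invariant, $\MS(F)$ and $\MS(\phi_t^*H)$ are disjoint at infinity for all $t$. By \cite[Propositions 5.4.4 and 5.4.14]{KS}, the direct image of $\mathcal{H}om(\mathrm{pr}^*F,\phi^*H)$ on $\R$ is therefore constant, with stalk $\RHom(F,H)$. Its global sections are $\RHom(F,\mathrm{pr}_*\phi^*H)=\RHom(F,q^*q_*H)$.

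Moreover $\MS(q_*H)\subset Z_P$. This is the estimate for non-proper direct images \cite[Theorem 1.16]{GS}, since $Z_M$ is closed and translation invariant on $\widetilde M=P\times\R$. Hence
$$\RHom(F,H)=\RHom(q_!F[1],q_*H)=\RHom(Y_L,q_*H)=\RHom(q^*Y_L,H).$$
As $q^*Y_L\in\Sh_{Z_M}(M)$, this proves the claim. Full faithfulness and compactness now follow from Propositions~\ref{prop:kappa} and~\ref{prop:sheaf}.

The same propositions give $\Wr_{S^*M\setminus\Omega}F=0$. Let $H'\in\Sh(P)$ have microsupport outside $U$. The direct image of $q^*H'$ on $M$ has microsupport outside $\Omega$, so it is right orthogonal to $F$. By adjunction $\RHom_{\Sh(P)}(q_!F,H')=0$. Hence $q_!F\in\TT$.

By Proposition~\ref{prop:bounded}, $Y_L$ lies in $\CC$ and is bounded below. The complexes $Q_cY_L=Q_c(q_!F[1])$ are bounded uniformly in $c$. So $Y_L$ is bounded by Proposition~\ref{prop:t}.
\end{proof}

\subsection{The image of a cylinder}

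\begin{proposition}\label{prop:cyl}
Let $G=\pi_1(M)$, and let $p\in P$ be a lift of a simple closed orbit $\Lambda$. There is a bijection $E\mapsto E'$ from irreducible local systems on $\Lambda$ to irreducible representations of $G_p$ such that $Y_{(\LL_\Lambda,E)}$ is a shift of $S(p,E')$.
\end{proposition}

\begin{proof}
\textit{Step 1: the sheaf on $M$.} The Floquet multipliers of $\Lambda$ are positive. So there are coordinates $(t,x,y)\in S^1\times\R^2$ near $\Lambda$, with $y$ increasing upwards, in which
$$X=\partial_t-\nu x\,\partial_x+\mu y\,\partial_y+O(x^2+y^2),\qquad \mu,\nu>0,$$
and the local stable manifold is $\{y=0\}$. Let $(\tau,\xi,\eta)$ be the dual coordinates.

Since $\lambda$ vanishes on $\LL_\Lambda$, the annulus $\LL_\Lambda\cap V_0$ is Legendrian in $S^*M$. The Lagrangian $\kappa(\LL_\Lambda)$ is the standard U-shaped filling of its double, which consists of a small positive and a small negative pushoff joined along cusp edges. Up to isotopy avoiding $Z_M$, we may shrink the annulus around the circle in which it meets $\cc$. It then becomes $S^1\times A_0$, where $A_0\subset S_0^*\R^2$ is a short arc around $-dy$.

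We may also push off by any positive contact vector field which crosses $V$ in the same direction as the Reeb field, since these form a convex set. That direction is the one of increasing $h$, because the Liouville field is a positive multiple of $\hat X$. The lift of $-\partial_y$ qualifies: along the annulus its Hamiltonian is $-\eta>0$, and $-\partial_yh=-\mu\eta>0$. So $\kappa(\LL_\Lambda)$ is isotopic to the product of the zero section of $T^*S^1$ with the U-shaped filling $D\subset T^*\R^2$ of the double of $A_0$.

Suppose first that $X$ equals its linearization. Then $\cc\cap\{\tau=0\}$ is $S^1$ times the downward conormal of the $x$-axis, and $A_0$ is a cocore of the ribbon $\{h=\tau=0\}$ of this Legendrian curve. So $D$ is its linking disk \cite[\S1.4]{GPS2}. It is isotopic, away from the stop, to the standard disk whose front bounds an eye
$$B=\{|x|<\delta,\ -f(x)<y\leq f(x)\}.$$
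This disk meets each cotangent fiber over the interior of $B$ once, and misses those outside $\overline B$. For general $X$, the set $\cc\cap\{\tau=0\}$ converges to the linear one under rescaling of $(x,y)$. So a small enough rescaling of the same isotopy avoids $Z_M$.

Hence $F_{\kappa(\LL_\Lambda,E)}$ vanishes outside $S^1\times\overline B$, and its microsupport lies in the downward conormal of the front. It is therefore $E'\boxtimes\kk_B$, where $E'$ is the family of Floer complexes with the fibers along $\Lambda$. Each of these has a single intersection point. So, up to a shift, $E'$ is the dual of $E$ twisted by a sign local system which does not depend on $E$. In particular $E\mapsto E'$ is a bijection on irreducibles.

\smallskip
\textit{Step 2: the object of $\CC_G$.} The lift of this sheaf to $\widetilde M$ is the sum of the translates of its part supported near the orbit $p$. So $Y=Y_{(\LL_\Lambda,E)}$ is induced from an object $Y'\in\CC_{G_p}$. The object $Y'$ is bounded, being a summand of $Y$. It is compact, because $\RHom(Y',-)$ is a retract of $\RHom(Y,\Ind_{G_p}^G-)$.

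By the local product structure near $\Lambda$, $Q_cY'$ vanishes unless $c$ meets the unstable leaf of $p$. If $c$ is the stable leaf of $p$, then $q^{-1}(c)$ meets $\R\times B$ in $\R\times(-\delta,\delta)\times\{0\}$. So $Q_cY'$ is a shift of $E'$.

Apply Proposition~\ref{prop:class} to the group $G_p$. Let $S(p',E'')$ be a composition factor of a cohomology object of $Y'$. Then the stable leaf of $p'$ meets the unstable leaf of $p$. The intersection point is fixed by a nontrivial element fixing both $p$ and $p'$, so $p'=p$. All composition factors thus have the form $E''\otimes\ell_p$. For $c\ni p$, the exact functor $Q_c$ sends this object to $E''$. Since $E'$ is irreducible, $Y'$ is a shift of $E'\otimes\ell_p$.
\end{proof}

\section{Generation and its consequences}\label{sec:proofs}

In this section $G=\pi_1(M)$.

\begin{proof}[Proof of Theorems~\ref{thm:gen}, \ref{thm:JH} and~\ref{thm:model}]
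By Proposition~\ref{prop:descent}, $\Tw\W(V)^{op}$ embeds in the compact bounded objects of $\CC_G$. By Proposition~\ref{prop:class}, each such object is a finite extension of shifts of simple objects $S(p,E')$. By Proposition~\ref{prop:cyl}, these are the images of the cylinders $(\LL_\Lambda,E)$. Since the embedding is exact and fully faithful, it is an equivalence, and the cylinders generate. This proves Theorems~\ref{thm:gen} and~\ref{thm:model}.

Compact bounded objects are closed under summands. By Proposition~\ref{prop:class} they are also closed under truncation, and the resulting t-structure has heart $\PP_G$. Theorem~\ref{thm:JH} follows from Lemma~\ref{lem:simple} by passing to opposite categories.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The objects whose factors lie in a given set of simple objects form a thick subcategory, and this subcategory is generated by the set. This gives (1).

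There are infinitely many closed orbits, while finitely many objects have only finitely many factors. So $\W(V)$ is not finitely split-generated. A homologically smooth category is finitely split-generated; see the proof of \cite[Theorem 2]{CLMM}. So is a wrapped category whose open-closed map hits the unit, by \cite{A10}, since a Hochschild cycle involves finitely many objects. This gives (2).

For (3), let $R$ be a local system of finite rank on $V$. Tensoring with $R$ is an exact functor which sends $(\LL_\Lambda,E)$ to $(\LL_\Lambda,E\otimes R)$, so it is t-exact. It sends a plane $L$ to a sum of copies of $L$. Fix $\Lambda$, and consider the finite set of eigenvalues of the monodromies of those $E$ for which $(\LL_\Lambda,E)$ is a factor of $L$. This set is then stable under multiplication by the eigenvalues of $R$ along $\Lambda$.

The group $G$ is residually finite, by \cite{He} and geometrization. So the class of $\Lambda$ has arbitrarily large order $n$ in finite quotients. Taking for $R$ the regular representation of such a quotient, we see that the set is stable under all $n$-th roots of unity. It is therefore empty, and $L$ has no factors.
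\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
For a suspension, $P=\R^2$ with its horizontal and vertical foliations, and $G$ acts by affine maps. The sheaf $\kk_{\{y\leq y(p)\}}$ has microsupport in $Z_P$, and agrees with $\kk_{(-\infty,p]}[-1]$ modulo $\NN$. So it equals $\ell_p$, and
$$S(p',E')_p=\bigoplus gE',$$
where the sum runs over the cosets $gG_{p'}$ with $y(gp')\geq y(p)$.

The group $G_p$ permutes freely the summands with $gp'\neq p$. They fall into countably many orbits. There are infinitely many, because $Gp'$ contains a translate of a lattice, and the $G_p$-invariant function $(x-x(p))(y-y(p))$ is unbounded on its points above $p$.

Apply Lemma~\ref{lem:hom}. Each free orbit contributes $\Hom_\kk(E,E')$ in degree $1$ to $\RHom(S(p,E),S(p',E'))$. The summand with $gp'=p$, if there is one, contributes $\RHom_{G_p}(E,gE')$, which has finite dimension and lies in degrees $0$ and $1$. This proves the first assertion.

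Now consider a set of simple objects whose local systems have rank one, and take a strictly unital minimal model of the full subcategory on them. Its morphisms of degree $0$ are multiples of identities. An $A_\infty$-operation with all inputs in degree $1$ has its output in degree $2$, so it vanishes. Hence the model depends, up to isomorphism, only on the cardinality of the set.

For the orbit category, this set is countably infinite. If $\kk$ is algebraically closed, all irreducible local systems on a circle have rank one, and the set of all simple objects has the cardinality of $\kk$. These objects generate by Theorem~\ref{thm:gen}. In neither case does the result depend on the monodromy.
\end{proof}

Matrices of different traces give torus bundles with different first homology. So Theorem~\ref{thm:torus} provides transitive flows, on non-homeomorphic manifolds, whose orbit categories are quasi-equivalent over every field.

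\section{Discussion and open questions}

\textbf{Other gradings.} The proof of Proposition~\ref{prop:class} starts from the top cohomology object, so it uses the $\Z$-grading in an essential way. It does not reach Lagrangians with nonzero Maslov class, such as the tori constructed in \cite[\S4.1]{CLMM}.

\begin{question}
Do the cylinders with local systems also generate the $\Z/2$-graded wrapped Fukaya category?
\end{question}

\textbf{Geometric local systems.} By Theorem~\ref{thm:JH}, a Lagrangian with trivial local system determines finitely many closed orbits, together with an irreducible polynomial for each factor.

\begin{question}
Which polynomials occur in this way?
\end{question}

\textbf{Recovering the flow.} By Theorem~\ref{thm:torus}, the bare category can forget the flow and even the manifold. The categories $\CC_G$ for the various subgroups $G$ remember more. By Proposition~\ref{prop:class}, $\CC_G$ has a nonzero compact bounded object exactly when some nontrivial element of $G$ fixes a point of $P$.

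\begin{question}
Do the compact bounded objects of the categories $\CC_G$, together with the induction functors between them, determine the flow up to orbit equivalence?
\end{question}

\end{document}
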